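\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\skel}{\mathrm{skel}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Testing Simultaneous Planarity of Two Graphs\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two graphs are \emph{simultaneously planar} if each can be drawn without crossings so that the two drawings coincide on all shared vertices and edges. Polynomial-time tests were known when the common graph is connected and in some restricted disconnected cases, while the general problem has been open for two decades. We give an $O(n^2\log n)$-time test for arbitrary pairs of graphs on $n$ vertices. The problem is known to be NP-complete for three or more graphs.
\end{abstract}

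\section{Introduction}

Consider two simple graphs $G_1=(V_1,E_1)$ and $G_2=(V_2,E_2)$ with \emph{common graph} $G=(V_1\cap V_2,E_1\cap E_2)$. We wish to know whether $G_1$ and $G_2$ have planar drawings that restrict to the same drawing of $G$. We show that this can be decided in polynomial time with no assumption on any of the three graphs.

The problem, also called \emph{simultaneous embedding with fixed edges} (SEFE), arises when two related networks are to be displayed so that they can be compared. It also contains several other planarity problems, among them clustered planarity and the planarity of partially embedded graphs~\cite{Sch}. Haeupler, Jampani and Lubiw~\cite{HJL} and Angelini et al.~\cite{ADFPR} solved it in linear time when $G$ is 2-connected. The case of connected $G$ was shown to be polynomial by Fulek and T\'oth~\cite{FT}, and quadratic by Bl\"asius, Fink and Rutter~\cite{BFR}. The general case is still listed as open in recent work~\cite{DFF}.

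In this paper we prove the following.

\begin{theorem}\label{thm:main}
Simultaneous planarity of two graphs with $n$ vertices in total can be tested in $O(n^2\log n)$ time.
\end{theorem}

The algorithm removes the 2-connected blocks of $G$ one at a time. The rest of the instance falls into bridges attached to the block, and these must be distributed among its faces. The main step is to show that a set of bridges fits into one face whenever every two of them do, and that this can be tested without choosing embeddings for the bridges. After all such blocks are gone the common graph is a forest, and the algorithm of~\cite{BFR} applies.

Section~\ref{sec:background} surveys earlier work. In Section~\ref{sec:weak} we review weak embeddings and prove a lemma on merging them, and in Section~\ref{sec:sync} we review synchronized planarity. Section~\ref{sec:main} gives the algorithm, its running time, and a way to find the embeddings.

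\subsection{Background}\label{sec:background}

The problem goes back to Erten and Kobourov~\cite{EK}. Gassner et al.~\cite{GJPSS} proved it NP-complete for three graphs. Haeupler et al.~\cite{HJL} conjectured that it is polynomial for any number of graphs if every two of them have the same intersection. However, this case too is NP-complete~\cite{Sch}, even for three graphs that share a tree~\cite{ADN}. Thus two is the only number of graphs for which the complexity was unknown.

J\"unger and Schulz~\cite{JS} showed that two graphs are simultaneously planar exactly when they have planar embeddings that agree in two respects: the cyclic order of the common edges at each vertex, and the relative positions of the components of $G$. When $G$ is connected only the first condition matters. Bl\"asius and Rutter~\cite{BRpq} handled this case when $G_1$ and $G_2$ are 2-connected. The full connected case followed from the algorithm of Fulek and T\'oth~\cite{FT} for clustered planarity, by a reduction of Angelini and Da Lozzo~\cite{ADsefe}.

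Relative positions have so far been handled only when the cyclic orders are strongly restricted. There are polynomial algorithms when every component of $G$ has a fixed embedding~\cite{BRdis}, and when every component is 2-connected or has maximum degree three~\cite{Sch}. Bl\"asius, Karrer and Rutter~\cite{BKR} extended the latter class with a cubic algorithm, which requires certain cutvertices and separation pairs to have common degree at most three.

We use several ideas from earlier work. Splitting a graph into bridges and separating the conflicting ones is the method of Auslander and Parter~\cite{AP}. Bridges in the union of the two graphs, and links between the edges of a P-node, are used in~\cite{BKR}, where a 2-connected \emph{component} of $G$ is replaced by cycles. Expressing embedding choices by Boolean equations follows~\cite{HJL,ADFPR}. The new difficulty with a \emph{block} of $G$ is that many bridges may contain common edges at the same cutvertex, and these edges must be interleaved in the same way in both graphs.

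\section{Weak embeddings}\label{sec:weak}

All drawings in this paper are piecewise linear. The \emph{rotation} of a vertex is the cyclic order of its edges.

A \emph{host} is a loopless multigraph $H$ with a rotation at each vertex. Its \emph{thickening} is the oriented surface made of a disc $D_a$ for every vertex $a$ and a band for every edge, attached in the order of the rotations. A \emph{graph over $H$} is a multigraph $X$ with an incidence-preserving map that sends vertices to vertices of $H$ and edges to edges of $H$. A \emph{realization} of $X$ is an embedding in the thickening in which each vertex lies in its disc and each edge passes from one disc to the other through its band, once.

Equivalently, a realization is a linear order of the edges in each band such that, around the boundary of each disc, the edges of two distinct vertices $x,y$ never alternate in the pattern $x,y,x,y$. The rotation of a vertex is the order in which its edges meet the boundary of its disc.

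When a realization exists, the map $X\to H$ is called a \emph{weak embedding}. Akitaya, Fulek and T\'oth~\cite[Theorem~1]{AFT} showed that this can be decided in $O(m\log m)$ time, where $m$ is the number of edges of $X$. (Unused parts of $H$ are discarded. Parallel edges can be removed by subdividing every edge of $H$ and of $X$.)

We say that two finite subsets of a circle \emph{avoid} each other if the circle can be cut at two points into two closed arcs, one containing the first set and the other containing the second.

\subsection{Merging realizations}

We show that disjoint graphs over a host obstruct one another only in pairs, and that they do not constrain one another's rotations. This is closely related to the Hanani--Tutte theorem of Fulek and Kyn\v{c}l~\cite{FK}, which also preserves rotations. We give a direct proof. It uses the \emph{derivative} of a graph map, introduced by Minc~\cite{Minc} and developed in~\cite{Sko,CDPP,FK,AFT}.

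We first need a variant of a known fact about plane bipartite graphs (see~\cite{BFR}).

\begin{lemma}\label{lem:split}
Let $\Delta$ be a disc whose boundary is divided into left, top, right and bottom arcs. Let a bipartite multigraph, with left and right vertices, be drawn without crossings in the interior of $\Delta$. Suppose that each left {\rm[}right{\rm]} vertex has at most one additional edge, which runs to the left {\rm[}right{\rm]} arc without crossings. Then some simple curve from the top arc to the bottom arc has all left vertices and their additional edges on its left, has all right vertices and their additional edges on its right, and crosses every other edge exactly once.
\end{lemma}

\begin{proof}
Place $\Delta$ in the sphere. The left arc and the additional edges ending on it form a tree. Collapse this tree to a left vertex, and do the same on the right. The top and bottom arcs become two more edges of a plane bipartite multigraph.

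Put a new point in every face, and join it within the face to all left vertices on the boundary. Two faces that share an edge share a left vertex, so the new arcs form a connected graph containing all left vertices. Take a spanning tree of it and add the left half of every edge. The boundary of a thin neighborhood of the resulting tree is a simple closed curve that separates the two classes and crosses every edge once. In particular it crosses the top and bottom arcs once each, and its part inside $\Delta$ is the required curve.
\end{proof}

\begin{lemma}\label{lem:merge}
Let $X=X_1\sqcup\dots\sqcup X_t$ be a disjoint union of graphs over $H$. Suppose that a realization of each $X_j$ is given, and that $X_i\sqcup X_j$ has some realization whenever $i\ne j$. Then $X$ has a realization in which every vertex has the same rotation as in the given realizations.
\end{lemma}

\begin{proof}
Isolated vertices of $X$ can be added last, so we delete them, together with the unused edges of $H$. Let $w(s)\ge1$ be the number of edges of $X$ over the host edge $s$. We use induction on
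\[
\Phi(X)=\sum_{s\in E(H)}\bigl(w(s)-1\bigr).
\]
We construct a graph $X'$ over a new host $H'$ in two steps. The construction does not depend on any realization.

\step{Expanding the discs.}
Fix a host vertex $a$, and view its edges as points on a circle, in the order of its rotation. For a vertex $x$ over $a$, let $S(x)$ be the set of host edges used by the edges of $x$. Any two vertices $x,y$ over $a$ occur together in some realization, so $S(x)$ and $S(y)$ avoid each other. In particular, a set of three or more points is $S(x)$ for at most one $x$.

For each set $S$ with $|S|\ge2$ that occurs as some $S(x)$, draw one straight-line tree $Y_S$ with leaf set $S$. It is a \emph{chord} if $|S|=2$, and otherwise a star centered in the interior of the convex hull of $S$. Since the sets avoid each other, distinct trees meet only on the circle. Replace $a$ by this plane graph: the point $s$ becomes a vertex $(a,s)$ at which the old edge $s$ now ends. Replace each $x$ by vertices $x_s$ over $(a,s)$, for $s\in S(x)$, where $x_s$ inherits the edges of $x$ over $s$. If $|S(x)|\ge2$, join these vertices by a copy of $Y_{S(x)}$. Doing this for all $a$ gives a graph $X^+$ over a host $H^+$. Each $x_s$ has at most one new edge.

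Suppose a union of components of $X$ is realized. We realize the corresponding part of $X^+$, keeping the orders in the old bands. Let $x,y$ be vertices over $a$ that both use $s$ and both use some other host edge. They do not alternate. So if we go around $D_a$ starting at $s$, we meet, up to exchanging $x$ and $y$, first the edges of $x$ over $s$, then those of $y$ over $s$, then the other edges of $y$, and finally the other edges of $x$. If $S(x)\neq S(y)$, the order of $x$ and $y$ along $s$ therefore matches the order of their trees at $(a,s)$. If they have the same chord, their new edges can run in parallel along it. The disc of $(a,s)$ then shows the same pattern as $D_a$, restricted to the vertices that use $s$, with the other edges of each vertex merged into one. Hence no two vertices alternate there, and we have a realization. Contracting the new edges restores the original rotations.

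Conversely, the thickening of $H^+$ lies in that of $H$, with all new bands inside the discs $D_a$. So contracting the new edges turns a realization of $X^+$ into one of $X$.

\step{Contracting the old bands.}
For each old edge $s=ab$, unite its band with the discs of $(a,s)$ and $(b,s)$ into a single disc $\Delta_s$. This gives the host $H'$, which is loopless because a chord joins two different old edges. In $X^+$, contract each connected component $K$ of the subgraph formed by the edges over $s$ to a single vertex, dropping loops. This gives $X'=X'_1\sqcup\dots\sqcup X'_t$.

Performing the contractions inside the discs $\Delta_s$ turns a realization of a part of $X^+$ into one of the corresponding part of $X'$. We thus obtain a realization of each $X'_j$ from the given one of $X_j$, and each $X'_i\sqcup X'_j$ is realizable.

Suppose $X'$ has a realization with the rotations so obtained. Replace each contracted vertex by a small copy of its component $K$, drawn as in the realization of $X_j^+$ that it came from. The new edges leave $K$ in the correct cyclic order, so no crossings arise. Apply Lemma~\ref{lem:split} to each $\Delta_s$, with the vertices over $(a,s)$ on the left and those over $(b,s)$ on the right, and thicken the resulting curve to a band. This realizes $X^+$, and hence $X$, with the required rotations. So if $\Phi(X')<\Phi(X)$, we are done by induction.

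\step{The potential.}
Only chords can carry more than one edge of $X'$. Let $w'(c)$ be the number of edges over the chord $c$, so that $\Phi(X')=\sum_c(w'(c)-1)$. Every vertex $x_s$ has an edge over $s$. Therefore, for every end $(a,s)$ of an old edge,
\begin{equation}\label{eq:pot}
\sum_{\text{chords $c$ at }(a,s)}\bigl(w'(c)-1\bigr)\;\le\; w(s)-1 .
\end{equation}
Summing over all ends gives $2\Phi(X')\le2\Phi(X)$. It remains to treat the case where \eqref{eq:pot} is always an equality.

Call $s$ \emph{heavy} if $w(s)\ge2$. At an end $(a,s)$ of a heavy edge, equality means that there is exactly one chord $c=\{s,s'\}$ and that $w'(c)=w(s)$. Then $s'$ is heavy too, and the same holds at $(a,s')$. Hence every vertex over $a$ that uses $s$ or $s'$ has degree two, with one edge over each. It follows that the heavy edges split into closed trails of $H$, and that the edges of $X$ over such a trail $W$ form components that are cycles winding around $W$.

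Each such cycle is realizable. In a realization, its edges keep their left-to-right order as we follow $W$ through a disc. After one round of $W$ they have been permuted in an order-preserving way, and so not at all. Thus the cycle winds around $W$ exactly once.

Keep one cycle for each trail, and delete the others for the moment. Now every band carries one edge. The sets $S(x)$ at a host vertex are disjoint and avoid each other, so we have a realization. Its rotations are dictated by the host, and therefore agree with the given ones. Finally, put the deleted cycles back as parallel copies of the retained ones. Their vertices have degree two and so have only one possible rotation.
\end{proof}

\section{Synchronized planarity}\label{sec:sync}

From now on we describe an instance by its union graph. A vertex of only one graph can be added to the other as an isolated vertex. An \emph{instance} is then a multigraph $U$ in which every edge is either \emph{common}, a \emph{1-edge} or a \emph{2-edge}; edges of the last two kinds are \emph{private}. The spanning subgraph $G$ consists of the common edges, and $G_i$ consists of the common edges and the $i$-edges. A \emph{simultaneous drawing} is a drawing of $U$ on the sphere in which every crossing is between a 1-edge and a 2-edge. After a small perturbation, this is the same as a pair of planar drawings that agree on $G$.

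We use the following theorem of Bl\"asius, Fink and Rutter~\cite{BFR}. Suppose we are given a loopless multigraph with $m$ edges, some disjoint pairs of its vertices, and for each pair a bijection between their edges. Then one can decide in $O(m^2)$ time whether there is a planar embedding in which paired vertices have opposite rotations under the bijections.

They apply this to connected common graphs. Their reduction works equally well for forests, where relative positions play no role (compare~\cite{ADpipes}). We include the argument.

\begin{lemma}\label{lem:forest}
A connected instance with $m$ edges whose common graph is a forest can be tested in $O(m^2)$ time.
\end{lemma}

\begin{proof}
Two drawings of a forest on the sphere with the same rotations differ by an orientation-preserving homeomorphism. So we only need planar embeddings of $G_1$ and $G_2$ that order the common edges in the same way at every vertex.

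Take disjoint copies of $G_1$ and $G_2$. For each vertex $v$ with a common edge, add vertices $b^1_v$ and $b^2_v$, joined by one parallel edge for every common edge at $v$. Give $b^i_v$ a pendant edge for every $i$-edge at $v$, and pair it with the copy of $v$ in $G_i$. Rotations of $b^1_v$ and $b^2_v$ are planar exactly when they order the parallel edges oppositely. Hence the solutions correspond to embeddings of $G_1$ and $G_2$ that order the common edges oppositely at every vertex. Now reflect $G_2$.
\end{proof}

\section{Simultaneous planarity when the common graph is arbitrary}\label{sec:main}

We now prove Theorem~\ref{thm:main}. We may assume that $G_1$ and $G_2$ are planar, so that $U$ has $O(n)$ edges, and that $U$ is connected. By a \emph{block} we mean a block of $G$ that contains a cycle. We subdivide every private edge once, so that no private edge joins two vertices of a block.

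Fix a block $B$. A \emph{bridge} $\beta$ of $B$ is a connected component of $U-V(B)$ together with the edges joining it to $B$. The vertices of the component are the \emph{inner} vertices of $\beta$, the joining edges are its \emph{ports}, and their ends in $B$ form its set $A_\beta$ of \emph{attachments}. Every edge outside $B$ lies in exactly one bridge, and so does every other block. Since $B$ is a maximal 2-connected subgraph of $G$,
\begin{equation}\label{eq:nopath}
\text{no path of common edges in a bridge joins two distinct attachments.}
\end{equation}

In any embedding of $B$, every face is a disc bounded by a cycle. In a simultaneous drawing, every bridge lies in a single face of $B$. We will also use the following observation:
\begin{equation}\label{eq:wheel}
\parbox{0.85\textwidth}{if a vertex set $A$ lies on a face of some embedding of $B$, then all cycles of $B$ through $A$ visit it in the same cyclic order, up to reversal.}
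\end{equation}
To see this for $|A|\ge3$, put a new vertex in the face and join it to $A$. With any cycle through $A$ it forms a subdivided wheel, so its rotation is the order of $A$ on that cycle, up to reversal.

\subsection{Bridges that share a face}

Let $C$ be a cycle of $B$. The host $H_C$ has two vertices, $1$ and $2$, joined by one edge for each vertex of $C$. These edges appear in the order of $C$ at vertex $1$, and in the reverse order at vertex $2$.

For a bridge $\beta$ with $A_\beta\subseteq V(C)$ we define a graph $X_\beta$ over $H_C$. It has one edge for each port of $\beta$, lying over the attachment of that port. If the port belongs to $G_i$, then the end of this edge over $i$ is the component of $G_i-V(B)$ that contains the inner end of the port. Otherwise the end over $i$ is a new leaf.

A realization of a union of such graphs is a linear order of the ports at each vertex of $C$, and hence a cyclic order of all ports around $C$. The requirement is that, for $i=1,2$, the ports in $G_i$ of two different components of $G_i-V(B)$ never alternate. A simultaneous drawing of some bridges in a disc bounded by $C$ provides such an order.

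Two bridges $\beta,\beta'$ with attachments on $C$ \emph{conflict along $C$} if $A_\beta$ and $A_{\beta'}$ do not avoid each other on $C$ and $X_\beta\sqcup X_{\beta'}$ has no realization. This depends on $C$ only through the cyclic order of $A_\beta\cup A_{\beta'}$, up to reversal.

\begin{lemma}\label{lem:disc}
Let $C$ be drawn as the boundary of a disc $D$, and let $F$ be a set of bridges with attachments on $C$. The bridges of $F$ have a joint simultaneous drawing in $D$ if and only if each of them has a simultaneous drawing in $D$ and no two of them conflict along $C$.
\end{lemma}

\begin{proof}
The conditions are necessary by the remarks above. Suppose they hold, and fix a drawing of each $\beta\in F$ in $D$.

Then $X_\beta\sqcup X_{\beta'}$ is realizable for any two bridges of $F$. If their attachments do not avoid each other, this holds because they do not conflict. If they do avoid each other, keep the order of the ports of each bridge, and at the two cut points put the ports of each bridge on the side of its own arc.

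\step{Shrinking the common parts.}
Consider the drawing of one bridge $\beta$. Let $Q$ be a component of the common graph on its inner vertices. By~\eqref{eq:nopath}, the common ports that end in $Q$, if there are any, all have the same attachment $v$. Let $\widehat Q$ be the union of $Q$, these ports, and all regions that they separate from the boundary of $D$. Any two of the sets $\widehat Q$ are either nested or disjoint outside $C$.

For each maximal $\widehat Q$ take a thin neighborhood $N_Q$, pinched at $v$ if $Q$ has common ports. The sets $N_Q$ are closed discs, disjoint outside $C$, and together they contain all inner vertices and common edges of $\beta$. Apart from $v$, the drawing meets the boundary of $N_Q$ only in private edges that enter $N_Q$ and end at $Q$.

Replace the contents of $N_Q$ by a single vertex $q$, at which these private edges now end. If $Q$ has common ports, keep one of them as an edge $qv$. This gives a drawing of a \emph{reduced} bridge $\beta^*$, possibly with loops and parallel edges. Its common edges are all ports, and each inner vertex has at most one of them.

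The graph $Q$ is connected in both $G_1$ and $G_2$, and a path that avoids $V(B)$ can enter or leave $N_Q$ only through $Q$. So two retained ports lead to the same component of $G_i-V(B)$ after the reduction if and only if they did so before. Hence $X_{\beta^*}$ is a subgraph of $X_\beta$, and the graphs $X_{\beta^*}$ are realizable in pairs.

\step{Merging.}
Apply Lemma~\ref{lem:merge} to the graphs $X_{\beta^*}$, with the realizations given by the drawings of the reduced bridges. We get an order of all their ports around $C$. For $i=1,2$, the components of the reduced $G_i-V(B)$ do not alternate in this order, and the ports of each component have the same cyclic order as before.

For each $i$ separately, draw the components that have ports as non-crossing stars in $D$. Replace the center of each star by a small copy of the original drawing of its component, and copy the components without ports anywhere. This is a crossing-free drawing of the reduced $G_i$ in which every inner vertex has its original rotation.

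The common edges are pendant edges attached to $C$, and they appear in the same order in the two drawings. So a homeomorphism of $D$ that fixes the boundary makes the two drawings agree on these edges and on all inner vertices. Superimposing them gives a simultaneous drawing of all the reduced bridges.

\step{Restoring the common parts.}
At an inner vertex $q$, the edges of $G_1$ are in their original cyclic order, and so are the edges of $G_2$. At most one edge belongs to both. We can therefore restore the original cyclic order of all edges at $q$ by moving 1-edges past 2-edges close to $q$. This creates only permitted crossings. Now take a thin neighborhood of $q$ and its common edge, if it has one, pinched at $C$. Its boundary meets the drawing in the same pattern as the boundary of $N_Q$ did, and we paste the original contents of $N_Q$ into it.
\end{proof}

\subsection{Removing a block}

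A \emph{placement} for $B$ is a planar embedding of $B$ together with a choice, for each bridge, of a face that contains its attachments. It is \emph{conflict-free} if no two bridges in the same face conflict along the boundary of that face.

Given a placement, we make each bridge $\beta$ into an instance $U_\beta$ of its own. Add to $\beta$ a new vertex $c$, and join $c$ to each attachment by a path of two common edges. If $|A_\beta|\ge3$, join the middle vertices of these paths in a cycle of 1-edges, in the order of $A_\beta$ around the face of $\beta$. By~\eqref{eq:wheel}, $U_\beta$ does not depend on the placement.

\begin{lemma}\label{lem:reduce}
The instance $U$ has a simultaneous drawing if and only if $B$ has a conflict-free placement and every $U_\beta$ has a simultaneous drawing.
\end{lemma}

\begin{proof}
A simultaneous drawing of $U$ defines a placement, which is conflict-free by Lemma~\ref{lem:disc}. To draw $U_\beta$, erase everything except $\beta$ and draw the new edges outside the face of $\beta$.

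Conversely, fix a conflict-free placement and consider a simultaneous drawing of $U_\beta$. If $|A_\beta|\ge3$, then $c$ is the center of a wheel in $G_1$. So in all cases the new paths leave $c$ in the order of $A_\beta$ around the face of $\beta$, up to reversal. Erase the cycle of 1-edges. The new paths are common, so nothing crosses them. A thin neighborhood of their union, pinched at the attachments, is a disc whose interior misses $\beta$ and whose boundary visits $A_\beta$ in this order. The complementary disc contains $\beta$, and we can map it homeomorphically onto the face of $\beta$ with the attachments in their places. Thus each bridge can be drawn in its own face. Now apply Lemma~\ref{lem:disc} to every face.
\end{proof}

By~\eqref{eq:nopath}, the new common edges of $U_\beta$ lie on no common cycle. So the blocks of $U_\beta$ are exactly the blocks of $U$ that lie in $\beta$. Moreover $U_\beta$ is connected, and it still has no private edge joining two vertices of a block.

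\step{The algorithm.}
Keep a list of instances, initially just $U$. While some instance on the list has a block $B$, look for a conflict-free placement for $B$. If there is none, reject. Otherwise replace the instance by the instances $U_\beta$. When no blocks remain, accept if and only if every instance passes the test of Lemma~\ref{lem:forest}.

\medskip
The algorithm is correct by Lemma~\ref{lem:reduce}, and it removes each block of the original common graph at most once. It remains to explain how to find placements.

\subsection{Finding a conflict-free placement}

\begin{lemma}\label{lem:place}
Let $B$ be a block with $b$ edges and $t$ bridges, in an instance with $m$ edges. In $O(m(b+t\log m))$ time we can find a conflict-free placement for $B$ or determine that there is none.
\end{lemma}

\begin{proof}
We reject if $B$ is not planar. If $A_\beta$ is a single vertex or the two ends of an edge of $B$, we put $\beta$ in a face at that vertex or edge. There $A_\beta$ avoids every other set, so we ignore such bridges from now on.

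\step{The SPQR-tree.}
We recall the standard facts about the SPQR-tree $T$ of $B$, which can be computed in linear time~\cite{DT,GM}. Each node $\mu$ has a skeleton $\skel(\mu)$. This is a cycle of length at least three (S-node), three or more parallel edges (P-node), or a simple 3-connected graph (R-node). No two S-nodes and no two P-nodes are adjacent. Each tree edge corresponds to two twin \emph{virtual} edges with the same ends, its \emph{poles}; we direct twins oppositely. Each skeleton edge $e$ stands for a subgraph $B(e)$ of $B$, which is $e$ itself if $e$ is not virtual.

On each tree edge that has no P-node as an end, we insert a P-node whose skeleton consists of just two virtual edges. We call the inserted nodes and the S-nodes \emph{cycle nodes}, the original P-nodes \emph{bond nodes}, and the R-nodes \emph{rigid nodes}.

The embeddings of $B$ correspond to independent choices of embeddings of the skeletons. Gluing two skeletons along twin edges merges the two faces to the left of the twins, and also the two faces to their right. So a face $f$ of $B$ is made of one face $f_\mu$ of $\skel(\mu)$ for each node $\mu$ of a subtree $T_f$, and each face of a skeleton belongs to exactly one $f$. For $\mu\in T_f$, a tree edge at $\mu$ is in $T_f$ exactly when its virtual edge lies on $f_\mu$. The boundary of $f$ arises from that of $f_\mu$ by replacing each virtual edge $e$ with a path through $B(e)$. For $\mu\notin T_f$, the boundary of $f$ lies in $B(e)$ for a single edge $e$ of $\skel(\mu)$.

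\step{The subtree of a bridge.}
The \emph{projection} of a vertex $w$ of $B$ to a node $\mu$ is $w$ itself if $w$ is in $\skel(\mu)$, and otherwise the virtual edge $e$ with $w\in B(e)$. Let $\pi_\mu(\beta)$ be the set of projections of the attachments of $\beta$. Call $\beta$ \emph{active} at $\mu$ if $A_\beta$ is not contained in $B(e)$ for any edge $e$ of $\skel(\mu)$. Say that $\beta$ \emph{straddles} a tree edge if it has attachments other than the poles on both sides of that edge.

A bridge that straddles a tree edge is active at both of its ends. If $\beta$ is active at $\mu$, then it straddles the tree edge of every virtual edge in $\pi_\mu(\beta)$. If $\beta$ is active at two nodes, then it straddles every tree edge between them, since otherwise $A_\beta$ would lie on one side of that edge and the node on the other side would not be active. So the active nodes, if there are any, form a subtree $T_\beta$ whose edges are the straddled edges. Every attachment is a vertex of some skeleton in $T_\beta$, as we see by following its projections from an active node.

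Suppose $\beta$ is active nowhere. Then each node has a virtual edge $e$ with $A_\beta\subseteq B(e)$, and for some tree edge both twins have this property. So $A_\beta$ is the pair of poles $u,v$ of a P-node $\mu$. We call such a bridge \emph{polar} and put $T_\beta=\{\mu\}$.

We claim that $T_\beta\subseteq T_f$ for every face $f$ that contains $A_\beta$. For active nodes this is immediate from the description of faces. For a polar bridge, suppose that $T_f$ lies in the branch of $T-\mu$ at a neighbor $\nu$ of $\mu$. The skeleton of $\nu$ is simple, so no edge $e$ of it other than $uv$ has both $u$ and $v$ in $B(e)$. Hence $\nu\in T_f$, and $f_\nu$ contains $u$ and $v$. Faces of $\skel(\nu)$ are bounded by induced cycles, so $f_\nu$ contains the edge $uv$. This gives $\mu\in T_f$, a contradiction.

It follows that choosing a face of $B$ that contains $A_\beta$ is the same as choosing a face $f_\mu(\beta)$ of $\skel(\mu)$ for each $\mu\in T_\beta$, subject to two conditions:
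\begin{enumerate}
\item[(a)] $f_\mu(\beta)$ contains $\pi_\mu(\beta)$;
\item[(b)] for each edge $\mu\nu$ of $T_\beta$, the faces $f_\mu(\beta)$ and $f_\nu(\beta)$ are both to the left or both to the right of the twin edges.
\end{enumerate}
If $\mu$ lies in both $T_\beta$ and $T_{\beta'}$, then $\beta$ and $\beta'$ are in the same face of $B$ exactly when $f_\mu(\beta)=f_\mu(\beta')$.

\step{Equations for placements.}
We describe the choices that satisfy (a) by Boolean variables.

\smallskip\noindent{\bf Case 1:} {\it $\mu$ is a cycle node.} Both faces of the skeleton satisfy (a). For each $\beta$ with $\mu\in T_\beta$, a variable $y(\mu,\beta)$ selects one of them.

\smallskip\noindent{\bf Case 2:} {\it $\mu$ is a rigid node.} One variable selects between the two mirror embeddings of the skeleton. Two faces share at most a vertex, or an edge with its ends. So for an active bridge at most one face satisfies (a), and we reject if none does.

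\smallskip\noindent{\bf Case 3:} {\it $\mu$ is a bond node.} The projection of an active bridge contains at least two virtual edges. By (a) it must contain exactly two, they must be consecutive around the poles, and $f_\mu(\beta)$ is the face between them. Call such a pair of edges a \emph{link}. The links must form either disjoint paths on the edges of the skeleton or one cycle through all of them. We reject if any of this fails. One variable for each path or cycle gives its direction around the poles, and every assignment to these variables is attained by some embedding of the skeleton. A polar bridge at $\mu$ may use any face and needs no variable.

\smallskip
In each case, the side of a virtual edge in $\pi_\mu(\beta)$ on which $f_\mu(\beta)$ lies is given by a variable or its negation. So (b) is a system of equations of the forms $x=y$ and $x=\neg y$. Every placement gives a solution, and every solution comes from a placement. We solve the system, reject if it is inconsistent, and otherwise fix a placement $P_0$.

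\step{Finding the conflicts.}
Suppose that some placement puts $\beta$ and $\beta'$ in the same face $f$. If $T_\beta$ and $T_{\beta'}$ are disjoint, take an edge of $T_f$ that separates them. Its poles cut the boundary of $f$ into two paths, one containing $A_\beta$ and the other $A_{\beta'}$, so the bridges do not conflict. If both bridges are polar at the same node, they have the same two attachments, and again they do not conflict.

So we need only consider pairs whose subtrees meet and that are not both polar. For each such pair, we either find a cycle through all their attachments or learn that they never share a face.
\begin{enumerate}
\item If the face of one bridge in $P_0$ contains the attachments of both, we take its boundary. This always happens when one of them is polar.
\item Otherwise, if they share a rigid or bond node, then they use different faces of its skeleton in $P_0$. By Cases 2 and 3 they do so in every placement.
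\item Otherwise they share only cycle nodes. A bridge that is active at an inserted node is active at both of its neighbors, one of which is rigid. So the shared nodes are S-nodes, and hence there is just one, say $\mu$. No virtual edge $e$ of $\skel(\mu)$ lies in both projections. Replace each $e$ by the path through $B(e)$ on the $P_0$-face of $\beta$ if $e\in\pi_\mu(\beta)$, and on the $P_0$-face of $\beta'$ otherwise. This turns $\skel(\mu)$ into a cycle through $A_\beta\cup A_{\beta'}$.
\end{enumerate}
Call the pair \emph{conflicting} if we found a cycle and the pair conflicts along it. We test this with the algorithm of~\cite{AFT}. By~\eqref{eq:wheel}, a placement is conflict-free exactly when it puts the two bridges of every conflicting pair in different faces.

\step{Separating the conflicting pairs.}
For each conflicting pair $\beta,\beta'$, take a node $\mu$ that they share. If $\mu$ is a cycle node, we add the equation $y(\mu,\beta)=\neg y(\mu,\beta')$. If $\mu$ is a rigid or bond node and neither bridge is polar, then the pair came from item~1. By Cases 2 and 3 they share a face in every placement, so we reject.

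This leaves the conflicts of a polar bridge $\beta$ at a bond node $\mu$. They are all with bridges that are active at $\mu$, each of which sits in the face of its link. If the links at $\mu$ form paths, then every embedding of the skeleton has a face that is not the face of a link, and we put $\beta$ there. If they form a cycle, then the faces are exactly the links, whatever the values of the variables. In that case we put $\beta$ in a link that carries no bridge conflicting with it, and reject if there is no such link.

If we have not rejected, then a conflict-free placement exists if and only if the enlarged system of equations has a solution, and any solution yields one.

\step{Time.}
Let $p_\beta$ be the number of ports of $\beta$, so that $\sum_\beta p_\beta\le m$. All the graphs $X_\beta$ can be built in $O(m)$ time. A table of the projections of all vertices of $B$ to all nodes takes $O(b^2)$ time. From it we get the subtrees $T_\beta$, the equations (b), and $P_0$ in $O(bm)$ time. Within the same bound we record, for each bridge, which vertices lie on its face in $P_0$ and in what positions.

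Root $T$. Two subtrees meet exactly when the top node of one lies in the other, so a shared node $\mu$ of a pair is found in constant time. If item~1 does not apply, then item~3 applies exactly when $\mu$ is an S-node and the two projections have no virtual edge in common. The cyclic order of $A_\beta\cup A_{\beta'}$ is obtained by sorting: in item~1 by position on the face, and in item~3 by position in $\skel(\mu)$ and then on the relevant face. Including the test of~\cite{AFT}, a pair takes $O((p_\beta+p_{\beta'})\log m)$ time, which sums to $O(tm\log m)$. Finally, the $O(bt+t^2)$ equations are solved in linear time by a graph search.
\end{proof}

\subsection{Running time}

Let $m_0=O(n)$ be the number of edges after the initial subdivision. We first show that the instances stay small. Call the vertices added in forming the instances $U_\beta$ \emph{auxiliary}. They never lie in a block, so they are never attachments. Let $\Psi$ be the sum of $\max(\deg v-2,\,0)$ over all non-auxiliary vertices $v$ of all instances on the list. Initially $\Psi\le2m_0$.

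Suppose we remove a block $B$, and let $v\in V(B)$ be an attachment of $r$ bridges, with $d_1,\dots,d_r$ ports at $v$. Since $v$ has at least two edges in $B$, it contributes at least $d_1+\dots+d_r$ to $\Psi$. It is replaced by $r$ copies of degrees $d_j+1$, which contribute $d_1+\dots+d_r-r$. Vertices outside $B$ keep their degrees. So $\Psi$ drops by at least $\sum_\beta|A_\beta|$.

Over the whole run, the sum of $|A_\beta|$ over all bridges of all removed blocks is therefore at most $2m_0$. Each attachment causes at most three new edges, so the instances on the list never have more than $7m_0$ edges in total. Each bridge has an attachment, so there are at most $2m_0$ bridges in total. The removed blocks are edge-disjoint subgraphs of the original common graph, so they have at most $m_0$ edges in total.

Summing the bound of Lemma~\ref{lem:place} over all blocks now gives $O(m_0^2\log m_0)$. Finding a block and its bridges, and building the new instances, takes $O(m_0)$ time per block. The final applications of Lemma~\ref{lem:forest} take $O(m_0^2)$ time together. This completes the proof of Theorem~\ref{thm:main}.

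\subsection{Simultaneous planar drawings}

The test can also be used to find embeddings. Take a positive instance with at least three vertices, and go through all pairs of vertices that are not adjacent in $G_1$. Add a 1-edge between a pair whenever the instance remains positive. At the end $G_1$ is a triangulation. Otherwise, in a simultaneous drawing, we could add an edge to the drawing of $G_1$ that crosses only 2-edges, and this edge would have been accepted when its pair was tried. Then do the same for $G_2$.

Each triangulation has a unique embedding up to reflection. So one of the two relative orientations induces the same embedding of $G$ in both graphs, including the relative positions. Deleting the added edges gives compatible embeddings of the original graphs, after $O(n^2)$ calls to the test. These embeddings can be turned into drawings as in~\cite{JS}.

\section{Conclusions}

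We have shown that simultaneous planarity of two graphs can be tested in $O(n^2\log n)$ time, whatever their common graph. With the known hardness results, this determines the complexity of the problem for every number of graphs. The proof depends on there being two graphs because a band of the host $H_C$ has two ends, one for each graph.

We do not claim that the running time is optimal. When the common graph is 2-connected, the linear-time algorithms of~\cite{HJL,ADFPR} are faster. The logarithmic factor in our bound comes only from the pairwise conflict tests, and removing it would match the quadratic bound of~\cite{BFR} for connected common graphs. We do not know a subquadratic algorithm even for that case.

\end{document}
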